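\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonvanishing at zeros of Dirichlet $L$-functions]{Nonvanishing of $\GL_2$ $L$-functions at the zeros of a Dirichlet $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}
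\subjclass[2020]{11F66, 11M26}
\keywords{$L$-functions; common zeros; discrete moments; linear independence conjecture}

\begin{abstract}
We prove that the $L$-function of a holomorphic or weight zero Maass newform is nonzero at a positive proportion of the zeros of $\zeta(s)$, or of any Dirichlet $L$-function. The proportion is bounded below by an absolute constant. We also show that $\zeta(2\rho-\frac12)\neq0$ for a positive proportion of the zeros $\rho$ of $\zeta(s)$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Main results}

Let $\psi$ be a primitive Dirichlet character modulo $q\geq1$, so that $L(s,\psi)=\zeta(s)$ when $q=1$, and let $\rho=\beta+i\gamma$ range over the nontrivial zeros of $L(s,\psi)$. Counted with multiplicity, the number of zeros with $T<\gamma\leq 2T$ is
\begin{equation}\label{eq:count}
\Big(\frac{1}{2\pi}+o(1)\Big)T\log T.
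\end{equation}
One expects the $L$-function of any other cuspidal automorphic representation to vanish at only finitely many $\rho$. For a function $F$, define
\[
\NN(T;\psi,F):=\#\{\rho\colon T<\gamma\leq 2T,\ F(\rho)\neq0\},
\]
where each zero is counted once.

When $F$ is another Dirichlet $L$-function, one can bound $\NN(T;\psi,F)$ from below by averaging $F(\rho)$. This is how Conrey, Ghosh, and Gonek \cite{CGG1} found simple zeros of the zeta function of a quadratic field, with a positive proportion under the Riemann hypothesis. (See Banks and Loftus \cite{BL} for recent work.) Banks \cite{Banks} proved that a Dirichlet $L$-function is nonzero at $T^{1/2-o(1)}$ or more of the zeros up to height $T$ of any cuspidal $\GL_n$ $L$-function, $n\geq 2$. He raised the problem of exchanging the roles of the two $L$-functions \cite[\S1.1]{Banks}.

A second line of work compares orders of vanishing; see Fujii \cite{Fujii5}, Murty and Murty \cite{MM}, and Bombieri and Perelli \cite{BP}. Let $\mathscr{A}$ be the set of cuspidal newforms of any level and nebentypus which are either holomorphic of weight at least $1$ or Maass forms of weight $0$. Extending work of Raghunathan \cite{Rag}, Booker \cite[Corollary 1.9]{Booker} proved that if $f\in\mathscr{A}$, then $L(s,f)$ vanishes to lower order than $L(s,\psi)$ at infinitely many $\rho$. These zeros could be multiple, so this leaves open the possibility that $L(\rho,f)=0$ for every $\rho$. We obtain the correct order of magnitude for the number of zeros at which $L(\rho,f)\neq0$.

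\begin{theorem}\label{thm:main}
There exists an absolute constant $c>0$ with the following property. If $f\in\mathscr{A}$, $\psi$ is a primitive Dirichlet character, and $T$ is sufficiently large in terms of $f$ and $\psi$, then
\[
\NN(T;\psi,L(\,\cdot\,,f))\geq cT\log T.
\]
\end{theorem}

\begin{remark}
Nothing is assumed about the location or the simplicity of zeros, and we do not assume the Ramanujan conjecture. A proof of the Riemann hypothesis for Dirichlet $L$-functions was recently announced (see \cite{Liu}); we do not use it. The constant $c$ is small, and we have not computed it. Our method does not extend to $\GL_n$ with $n\geq3$.
\end{remark}

\begin{corollary}
Let $K$ be a non-Galois cubic field. If $T$ is sufficiently large, then $\zeta_K(s)$ and $\zeta(s)$ vanish to the same positive order at $cT\log T$ or more points with ordinate in $(T,2T]$.
\end{corollary}

\begin{proof}
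We have $\zeta_K(s)=\zeta(s)L(s,f)$ for a dihedral form $f\in\mathscr{A}$.
\end{proof}

\subsection{Application to linear independence}

The positive ordinates of the zeros of $\zeta(s)$ are conjectured to be linearly independent over $\Q$. Martin and Ng \cite{MN} and Li and Radziwi{\l}{\l} \cite{LR} gave evidence for this by showing that many terms of any arithmetic progression on the critical line are not zeros. The function $\zeta(2s-\frac12)$ has an Euler product and a functional equation of degree two, and our proof applies to it as well.

\begin{theorem}\label{thm:double}
There exists an absolute constant $c>0$ such that if $\psi$ is primitive and $T$ is sufficiently large in terms of $\psi$, then $\zeta(2\rho-\frac12)\neq0$ for at least $cT\log T$ distinct zeros $\rho$ of $L(s,\psi)$ with $T<\gamma\leq2T$.
\end{theorem}

Together with the Riemann hypothesis, the case $q=1$ says that for a positive proportion of the ordinates $\gamma$, the number $2\gamma$ is not an ordinate.

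We now describe the proof. Let $F$ be either $L(s,f)$ or $\zeta(2s-\frac12)$. If one computes $\sum F(\rho)$ by contour integration, then the left edge of the contour produces a sum of length $T^2$ involving primes, which we cannot estimate. We insert the factor $\chi(1-\rho)$, where $\zeta(s)=\chi(s)\zeta(1-s)$. Each edge then has a gamma factor of degree one, and the method of \cite{Gonek,CGG2} applies. The oscillation of $\chi(1-\rho)$ costs a factor of $\log T$ in the main term. We recover that factor by multiplying by a short approximation to $L(s,\psi)/L(1-s,\bar\psi)$. Finally, $|\chi(1-\rho)|\asymp T^{\beta-1/2}$ is large for zeros to the right of the critical line. We control such zeros by splitting $F$ according to length and playing high moments of the pieces against a zero density estimate.

\section{Preliminaries}

Write $s=\sigma+it$, $e(x)=e^{2\pi ix}$, $\LL=\log T$, and $\bar A(s)=\overline{A(\bar s)}$. Fix a sufficiently small absolute constant $\delta>0$, and put $y=T^\delta$. In an exponent, $O(\delta)$ denotes at most an absolute multiple of $\delta$, the multiple being independent of $\delta$. We always take $T$ large in terms of $F$ and $\psi$. In Sections 2 and 3, other implied constants may depend on $F$ and $\psi$.

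\subsection{Euler products of degree two}

In both cases, we have the absolutely convergent expansions
\[
F(s)=\sum_{n=1}^\infty\frac{\lambda(n)}{n^s}=\prod_p\prod_{j=1}^2(1-\alpha_j(p)p^{-s})^{-1},\qquad\sigma>1.
\]
If $F(s)=L(s,f)$, then $F$ is entire and $|\alpha_j(p)|\leq p^{7/64}$ \cite{KS}. If $F(s)=\zeta(2s-\frac12)$, then $F$ has a simple pole at $s=\frac34$, the $\alpha_j(p)$ are $\pm p^{1/4}$, and $\lambda$ is supported on the squares with $\lambda(k^2)=\sqrt k$. Let $\lambda_*=\lambda\bar\psi$, and let $F_*(s)=\prod_{p\nmid q}F_{*,p}(s)$ be its Dirichlet series.

\begin{lemma}\label{lem:F}
The function $F$ has the following properties.
\begin{enumerate}[\upshape(a)]
\item We have $F(s)=X(s)\bar F(1-s)$. There exist an integer $N\geq1$ and a constant $\omega$ of modulus $1$ such that $X(s)=\omega N^{1/2-s}\chi(s)^2(1+O(1/t))$ as $t\to\infty$ in any vertical strip.
\item Uniformly for $\alpha\in\R$, we have $\sum_{n\leq x}\lambda(n)e(n\alpha)\ll x^{3/4}$.
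\item Let $a,b\geq1$ and $h\neq0$ be integers, and let $Y\geq1$. If $W$ is supported in $[Y/4,4Y]^2$ and $W^{(i,j)}\ll_{i,j}Y^{-i-j}$ for all $i,j\geq0$, then
\[
\sum_{am-bn=h}\lambda(m)\overline{\lambda(n)}W(am,bn)\ll Y^{10/11}.
\]
\item There is a constant $B_F\geq 1$ such that $\sum_{p\leq x}(1+|\lambda(p)|^2)\frac{\log p}{p}\leq4\log x+B_F$ for $x\geq1$.
\item The function $F_*$ is holomorphic and nonzero at $s=1$. For small $z$ with $\re z>0$, we have
\[
\re\sum_p\frac{\lambda_*(p)}{p^{1+z}}=O(1),\qquad \re\sum_p\frac{|\lambda(p)|^2}{p^{1+z}}\geq-O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(s)=L(s,f)$. Part (a) follows from Stirling's formula, with $N$ the level of $f$. Part (b) is a weak form of Wilton's bound (see \cite[\S3]{Harcos}). Harcos \cite[Theorem 1]{Harcos} bounds the sum in (c) by $O((ab)^{-1/10}Y^{9/10+\epsilon})$ when $(a,b)=1$, and the general case follows upon dividing by $(a,b)$. Parts (d) and (e) hold because $L(1,f\otimes\bar\psi)\neq0$, while $L(s,f\times\bar f)$ has a simple pole at $s=1$ and its logarithm has nonnegative coefficients \cite[Chapter 5]{IK}.

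Let $F(s)=\zeta(2s-\frac12)$. Then $X(s)=\chi(2s-\frac12)$, and (a) holds with $N=4$ since
\begin{equation}\label{eq:chi}
\chi(s)=(t/2\pi)^{1/2-s}e^{i(t+\pi/4)}(1+O(1/t)).
\end{equation}
Parts (b), (d), and (e) are immediate. In (c), each term is $O(Y^{1/2})$ and corresponds to a solution of $(ak)^2-ab\,l^2=ah$. There are $O(Y^\epsilon)$ solutions in the given range. This follows from the divisor bound, together with the fact that a real quadratic field has $O(\log 2Y)$ units of height $Y^{O(1)}$.
\end{proof}

\subsection{The weight}

Given a Dirichlet series $A(s)=\sum a(n)n^{-s}$ and a smooth function $V\colon\R\to\R$ that vanishes on $[2,\infty)$, define
\[
A[V](s)=\sum_{n}\frac{a(n)}{n^s}V\Big(\frac{\log n}{\LL}\Big).
\]
The values of $V$ at negative arguments are irrelevant, so after multiplying by a fixed cutoff we may assume that $V$ has compact support. As in the treatment of smooth sieve weights by Green and Tao \cite[Appendix D]{GT}, we apply Fourier inversion to $e^xV(x)$. This gives a Schwartz function $\widehat V$ such that
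\begin{equation}\label{eq:fourier}
V\Big(\frac{\log n}{\LL}\Big)=\int_\R\widehat V(\xi)n^{-(1+i\xi)/\LL}d\xi.
\end{equation}
Whenever \eqref{eq:fourier} is used with variables $\xi_1,\xi_2,\ldots$, we write
\[
z_j=(1+i\xi_j)/\LL,\qquad\Xi=1+\max_j|\xi_j|.
\]

Fix a smooth function $w\colon\R\to[0,1]$, supported in $[-\delta,\delta]$, with $w(0)=1$. Define
\[
P=\Big(\frac{1}{L(\,\cdot\,,\psi)}\Big)[w],\qquad Q=\Big(\frac{L(\,\cdot\,,\psi)}{F}\Big)[w],
\]
which have length at most $y$, and
\begin{equation}\label{eq:H}
H(s)=q^{s-1/2}\chi(1-s)F(s)Q(s)\bar P(1-s).
\end{equation}
By Lemma \ref{lem:F}(a) and the identity $\chi(s)\chi(1-s)=1$, we have
\begin{equation}\label{eq:Hdual}
\overline{H(1-\bar s)}=\bar\omega\,(N/q)^{s-1/2}\chi(1-s)F(s)P(s)\bar Q(1-s)(1+O(1/t)).
\end{equation}
The coefficients of $F$, $1/L(\,\cdot\,,\psi)$, and $L(\,\cdot\,,\psi)/F$ are bounded by the multiplicative function $g$ given by
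\[
g(p)=1+|\lambda(p)|,\qquad g(p^k)=(k+1)^2p^{k/4}\quad(k\geq2).
\]
Note that $g(n)\ll n^{1/4+\epsilon}$ and that $\sum g(n)n^{-\sigma}$ converges for $\sigma>1$.

Sums over zeros are taken with multiplicity.

\begin{proposition}\label{prop:first}
There exist $T_1\in[T,T+1]$ and $T_2\in[2T-1,2T]$ such that
\[
\Big|\sum_{T_1<\gamma<T_2}H(\rho)\Big|=\Big(\frac1\pi\int_0^\infty w(x)dx+o(1)\Big)T\LL.
\]
\end{proposition}

\section{Proof of Proposition \ref{prop:first}}

Let $(A,B,\kappa)$ be either $(Q,P,q)$ or $(P,Q,N/q)$. Let $u(n)$ and $v(n)$ be the coefficients of $A$ and $B$, and put $a=\lambda*u$. Lemma \ref{lem:F}(b) implies that
\begin{equation}\label{eq:wilton}
\sum_{j\leq x}a(j)e(j\alpha)\ll yx^{3/4}.
\end{equation}
For $\alpha\in\Q$, let $\nu(\alpha)$ be the mean of $\psi(\ell)e(-\ell\alpha)$ over the reduced residues $\ell$ modulo any common multiple of $q$ and the denominator of $\alpha$. Define
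\[
K(s)=\kappa^{s-1}\chi(1-s)F(s)A(s)\bar B(1-s),\qquad
\MM(A,B,\kappa)=\sum_{m\leq y}\overline{v(m)}\sum_{j=1}^\infty\frac{a(j)}{j}\nu\Big(\frac{j}{\kappa m}\Big).
\]
The series over $j$ converges by \eqref{eq:wilton}.

\begin{lemma}\label{lem:J}
Let $\sigma_0=1+\delta$. Uniformly for $T\leq T_1<T_2\leq2T$, we have
\begin{align}
\frac{1}{2\pi i}\int_{\sigma_0+iT_1}^{\sigma_0+iT_2}K(s)ds&\ll T^{4/5},\label{eq:J0}\\
-\frac{1}{2\pi i}\int_{\sigma_0+iT_1}^{\sigma_0+iT_2}\frac{L'}{L}(s,\psi)K(s)ds&=\frac{T_2-T_1}{2\pi}\MM(A,B,\kappa)+O\Big(\frac T\LL\Big).\label{eq:J1}
\end{align}
\end{lemma}

\begin{proof}
Gonek's lemma (\cite{Gonek}, \cite[Lemma 1]{CGG2}) states that if $x>0$, then
\begin{multline*}
\frac{1}{2\pi i}\int_{\sigma_0+iT_1}^{\sigma_0+iT_2}\chi(1-s)x^{-s}ds\\
=e(-x)\mathbf 1_{T_1<2\pi x\leq T_2}+O\Big(x^{-\sigma_0}\Big(T^{\sigma_0-\frac12}+\sum_{i=1}^2\frac{T^{\sigma_0+\frac12}}{|T_i-2\pi x|+T^{1/2}}\Big)\Big).
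\end{multline*}
We expand the Dirichlet series and take $x=n/(\kappa m)$. The series with coefficients $a$ and $(\Lambda\psi)*a$ converge absolutely at $\sigma_0$, and these coefficients are $O(n^{1/4+\delta})$. Hence the error terms total $O(T^{3/4+O(\delta)})$. Now \eqref{eq:J0} follows from \eqref{eq:wilton}. Up to this error, the left side of \eqref{eq:J1} equals
\begin{equation}\label{eq:jl}
\sum_{m\leq y}\frac{\overline{v(m)}}{\kappa m}\sum_{T_1<2\pi j\ell/(\kappa m)\leq T_2}a(j)\Lambda(\ell)\psi(\ell)e\Big(-\frac{j\ell}{\kappa m}\Big).
\end{equation}

For the terms with $j>T^{1/2}$, we have $\ell\ll yT^{1/2}$, and we apply \eqref{eq:wilton} to the sum over $j$. These terms contribute $O(T^{7/8+O(\delta)})$. Likewise, the terms with $j>T^{1/2}$ contribute $O(T^{-1/8+O(\delta)})$ to $\MM(A,B,\kappa)$.

When $j\leq T^{1/2}$, we sum over $\ell$ first. Define
\[
E(r)=\sup\frac1x\Big|\sum_{\ell\leq x}\Lambda(\ell)\psi(\ell)e(-\ell\alpha)-\nu(\alpha)x\Big|,
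\]
where the supremum is over $T^{1/3}\leq x\leq T^2$ and rationals $\alpha$ with exact denominator $r$. We obtain the main term in \eqref{eq:J1} from \eqref{eq:jl}, with a further error
\begin{equation}\label{eq:err}
\ll T\sum_{r\leq qNy}C(r)E(r),\qquad C(r):=\sum_{\substack{j,m\leq T\\ j/(\kappa m)\text{ has denominator }r}}\frac{g(m)(g*g)(j)}{j}.
\end{equation}

We bound $C(r)$ by an Euler product. Suppose that $p^b\|r$, $p^i\|j$, and $p^k\|m$. If $p\nmid qN$, then $k\leq i$ when $b=0$, and $k=i+b$ when $b\geq1$. The corresponding local factors are
\[
\sum_{0\leq k\leq i}\frac{g(p^k)(g*g)(p^i)}{p^i}=1+O\Big(\frac{g(p)^2}{p}\Big),\qquad\sum_{i\geq0}\frac{g(p^{i+b})(g*g)(p^i)}{p^i}\ll g(p^b).
\]
If $p\mid qN$, then $k\leq i+b+O(1)$, and the local factor is again $O(g(p^b))$. By Lemma \ref{lem:F}(d), we have $C(r)\ll\LL^{O(1)}g(r)\prod_{p\mid r}O(1)$. Consequently,
\begin{equation}\label{eq:Cr}
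\sum_{\substack{r\leq qNy\\ d\mid r}}\frac{C(r)}{\varphi(r)}\ll\LL^{O(1)}d^{-7/10}.
\end{equation}

For a character $\vartheta$ induced by a primitive character $\vartheta'$, let
\[
\Delta(\vartheta)=\sup_{T^{1/3}\leq x\leq T^2}\frac1x\Big|\sum_{\ell\leq x}\Lambda(\ell)\vartheta'(\ell)-\mathbf 1_{\vartheta'=1}\,x\Big|.
\]
Expand $e(-\ell\alpha)$ in characters modulo $r$ when $(\ell,r)=1$. The Gauss sum of a character of conductor $d$ has modulus at most $\sqrt d$, so
\[
E(r)\ll T^{-1/4}+\frac{1}{\varphi(r)}\sum_{d\mid r}\sqrt d\sideset{}{^*}\sum_{\vartheta\bmod d}\Delta(\vartheta\psi),
\]
where the star restricts the sum to primitive characters. By \eqref{eq:Cr}, the error \eqref{eq:err} is
\[
\ll T^{4/5}+T\LL^{O(1)}\sum_{d\leq qNy}d^{-1/5}\sideset{}{^*}\sum_{\vartheta\bmod d}\Delta(\vartheta\psi).
\]
Let $C_0$ be a large constant. The terms with $d\leq\LL^{C_0}$ contribute $O(T/\LL)$ by the Siegel--Walfisz theorem. For the others, we use the estimate \cite[Chapter 28]{Dav}
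\[
\sum_{d\leq D}\ \sideset{}{^*}\sum_{\vartheta\bmod d}\max_{x\leq Y}\Big|\sum_{\ell\leq x}\Lambda(\ell)\vartheta(\ell)\Big|\ll(Y+Y^{5/6}D+Y^{1/2}D^2)(\log DY)^4.
\]
Distinct primitive $\vartheta$ give distinct primitive characters $(\vartheta\psi)'$, of conductor at most $qd$. Thus the sum of $\Delta(\vartheta\psi)$ over any dyadic range of $d\leq qNy$ is $O(\LL^5)$. The terms with $d>\LL^{C_0}$ therefore contribute $O(T\LL^{O(1)-C_0/5})$, which suffices.
\end{proof}

\begin{lemma}\label{lem:M}
We have
\[
\sqrt q\,|\MM(Q,P,q)|=\Big(2\int_0^\infty w(x)dx+o(1)\Big)\LL,\qquad\MM(P,Q,N/q)\ll1.
\]
\end{lemma}

\begin{proof}
Put $D=q$ in the first case and $D=qN$ in the second. Write $j=j_0j_1$ and $m=m_0m_1$, where $j_0m_0\mid D^\infty$ and $(j_1m_1,D)=1$. By the Chinese remainder theorem,
\begin{equation}\label{eq:CRT}
\nu\Big(\frac{j}{\kappa m}\Big)=\nu\Big(\frac{j_0}{\kappa m_0}\Big)\bar\psi(j_1)\psi(m_1)\frac{c_{m_1}(j_1)}{\varphi(m_1)},
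\end{equation}
where $c_m(j)$ is the Ramanujan sum. The first factor on the right vanishes unless $m_0\mid j_0D^3$.

In the definition of $\MM$, replace $a(j)/j$ by $a(j)/j^s$ with real $s>1$. By \eqref{eq:wilton}, we recover $\MM$ as $s\to1$. Apply \eqref{eq:fourier} to $u$ and $\bar v$. This replaces their cutoffs by $n^{-z_1}$ and $m^{-z_2}$, so that $a$ and $\bar v$ become multiplicative. For $p\nmid D$, let $a_i$ and $b_i$ be the values at $p^i$ of the resulting functions $a\bar\psi$ and $\bar v\psi$. By \eqref{eq:CRT}, the sum over $j$ and $m$ equals
\[
\mathcal B(s)\prod_{p\nmid D}\EE_p(s),\qquad\EE_p(s)=\sum_{i\geq0}\frac{a_i}{p^{is}}\Big(b_0+\cdots+b_i-\frac{b_{i+1}}{p-1}\Big).
\]
Here $\mathcal B(s)$ is the sum over $j_0$ and $m_0$. It converges uniformly and is bounded for $s\geq1$ and all $\xi_1,\xi_2$. Every term of $\EE_p(s)-F_{*,p}(s)$ contains a factor $p^{-z_1}$ or $p^{-z_2}$, so in the same range
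\[
\EE_p(s)/F_{*,p}(s)=1+O(g(p)^2p^{-1-1/\LL}).
\]
We may therefore let $s\to1$ under the integral sign. If $F_*^D$ denotes $F_*$ without its Euler factors at $p\mid D$, then
\begin{equation}\label{eq:Mint}
\MM(A,B,\kappa)=F_*^D(1)\iint\widehat w(\xi_1)\widehat w(\xi_2)\,\mathcal B(1)\prod_{p\nmid D}\frac{\EE_p(1)}{F_{*,p}(1)}\,d\xi_1d\xi_2.
\end{equation}
The product is $O(\LL^{O(1)})$ by Lemma \ref{lem:F}(d), so the region $\Xi>\LL^{1/2}$ contributes $o(1)$. In the remaining region, $z_1$ and $z_2$ tend to $0$ uniformly. Define
\[
G_p(s)=\frac{1}{(1-p^{-s})F_{*,p}(s)},\qquad G(s)=\prod_{p\nmid q}G_p(s).
\]
For $\sigma\geq1$, we have $G_p(s)=1+(1-\lambda_*(p))p^{-s}+O(p^{-3/2})$ and $|G_p(s)|\asymp1$.

Let $(A,B,\kappa)=(Q,P,q)$. Since $v$ is supported on integers coprime to $q$ and $\psi$ is primitive, only $j_0=m_0=1$ contributes to $\mathcal B(1)$. Thus $\mathcal B(1)=\nu(1/q)$, a constant of modulus $\sqrt q/\varphi(q)$. We have $\sum a_ip^{-i}=F_{*,p}(1)G_p(1+z_1)$, $b_1=-p^{-z_2}$, and $b_i=0$ for $i\geq2$. Hence
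\begin{align*}
\frac{\EE_p(1)}{F_{*,p}(1)}&=p^{-z_2}G_p(1)+(1-p^{-z_2})G_p(1+z_1)\\
&=\frac{G_p(1+z_1)G_p(1+z_2)}{G_p(1+z_1+z_2)}\big(1+O(p^{-3/2})\big).
\end{align*}
The last factor is continuous in $(z_1,z_2)$ and equals $1$ at the origin, so its product over $p$ is $1+o(1)$. Since $G(1+z)\sim\varphi(q)/(qF_*(1)z)$ as $z\to0$, we find that
\[
F_*(1)\prod_{p\nmid q}\frac{\EE_p(1)}{F_{*,p}(1)}=(1+o(1))\frac{\varphi(q)}{q}\Big(\frac{\LL}{1+i\xi_1}+\frac{\LL}{1+i\xi_2}\Big).
\]
The first assertion follows from \eqref{eq:Mint} and the identities
\[
\int_\R\widehat w(\xi)d\xi=1,\qquad\int_\R\frac{\widehat w(\xi)}{1+i\xi}d\xi=\int_0^\infty w(x)dx.
\]

Let $(A,B,\kappa)=(P,Q,N/q)$. Now $a_1=\lambda_*(p)-p^{-z_1}$, $b_1=(1-\overline{\lambda_*(p)})p^{-z_2}$, and
\[
\EE_p(1)=1+\frac{a_1-b_1+a_1b_1}{p}+\frac{a_2b_2}{p^2}+O(p^{-5/4}).
\]
Also, $a_2b_2p^{-2}=-e_Fp^{-1-2z_2}+O(p^{-3/2})$, where $e_F=0$ for $L(s,f)$ and $e_F=1$ for $\zeta(2s-\frac12)$. Therefore,
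\[
\frac{\EE_p(1)}{F_{*,p}(1)}=1-\frac{1}{p^{1+z_1}}-\frac{|1-\lambda_*(p)|^2}{p^{1+z_2}}-\frac{1-\overline{\lambda_*(p)}}{p^{1+z_1+z_2}}-\frac{e_F}{p^{1+2z_2}}+O(p^{-5/4}).
\]
By Lemma \ref{lem:F}(e) and the pole of $\zeta(s)$, the sum over $p$ of each of the four fractions has real part bounded below. Their squares have bounded absolute sum. The product in \eqref{eq:Mint} is thus $O(1)$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
Choose $T_1$ and $T_2$ in the stated intervals so that $\frac{L'}{L}(\sigma+iT_j,\psi)\ll\LL^2$ for $-1\leq\sigma\leq2$. Integrate $\frac{1}{2\pi i}\frac{L'}{L}(s,\psi)H(s)$ around the rectangle $[1-\sigma_0,\sigma_0]\times[T_1,T_2]$. By the convexity bound $F(s)\ll t^{\sigma_0-\sigma}$, the horizontal edges contribute $O(T^{1/2+O(\delta)})$. By \eqref{eq:J1}, the right edge contributes
\[
-\frac{T_2-T_1}{2\pi}\sqrt q\,\MM(Q,P,q)+O(T/\LL).
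\]
Parametrize the left edge as $1-\bar s$ with $\re s=\sigma_0$, take complex conjugates, and apply \eqref{eq:Hdual} and
\[
\frac{L'}{L}(1-s,\bar\psi)=-\frac{L'}{L}(s,\psi)-\log\frac{qt}{2\pi}+O(1/t).
\]
The terms $O(1/t)$ contribute $O(T^{1/2+O(\delta)})$. The logarithm contributes $O(T^{4/5}\LL)$ by \eqref{eq:J0} and integration by parts. What remains is $O(T|\MM(P,Q,N/q)|+T/\LL)$ by \eqref{eq:J1}. Lemma \ref{lem:M} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:double}}

In this section, implied constants are independent of $F$ and $\psi$ unless indicated by a subscript. They may depend on $\delta$ and on the fixed smooth functions. Recall that $T$ is large in terms of $F$ and $\psi$.

\subsection{Moments on the critical line}

Let $\X$ be the random completely multiplicative function whose values $\X(p)$ are independent and uniformly distributed on the unit circle. For a Dirichlet polynomial $A(s)=\sum a(n)n^{-s}$, write $A(\X)=\sum a(n)\X(n)n^{-1/2}$.

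\begin{lemma}\label{lem:random}
For fixed $k\geq1$, we have $\mathbb E|(F[V]QP)(\X)|^{2k}\ll_k1$. The implied constant depends on $V$ only through bounds for finitely many of its derivatives.
\end{lemma}

\begin{proof}
By \eqref{eq:fourier}, we have
\[
(F[V]QP)(\X)=\iiint\widehat V(\xi_1)\widehat w(\xi_2)\widehat w(\xi_3)\exp\Big(\sum_{p\leq T^2}Y_p\Big)d\xi_1d\xi_2d\xi_3,
\]
where
\[
Y_p=\sum_{r=1}^\infty\frac{\X(p)^r}{rp^{r/2}}\Big((\alpha_1(p)^r+\alpha_2(p)^r)(p^{-rz_1}-p^{-rz_2})+\psi(p)^r(p^{-rz_2}-p^{-rz_3})\Big).
\]
Let $m(x)=\min(1,\Xi\LL^{-1}\log x)$. The $Y_p$ are independent and have mean zero. Since $|\alpha_j(p)|\leq p^{1/4}$, they satisfy $Y_p\ll m(p)g(p)p^{-1/2}$. Therefore,
\[
\mathbb E\Big|\exp\sum_{p\leq T^2}Y_p\Big|^{2k}\leq\exp\Big(O_k\Big(\sum_{p\leq T^2}\frac{(1+|\lambda(p)|^2)m(p)}{p}\Big)\Big).
\]
The function $m(x)/\log x$ is nonincreasing. By Lemma \ref{lem:F}(d) and partial summation, the last sum is at most
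\[
4+4\log(2\Xi)+B_F\min(2,\Xi/\LL).
\]
The final term is at most $1$ if $\Xi\leq\LL/B_F$. Otherwise it is at most $\log\Xi$, since $T$ is large. The expectation is thus $O_k(\Xi^{O_k(1)})$, and Minkowski's inequality finishes the proof.
\end{proof}

Part (ii) of the next lemma is a variant of the mollified second moments in \cite{Bernard,AT,BLTZ}, which also rest on shifted convolution sums.

\begin{lemma}\label{lem:line}
\begin{enumerate}[\upshape(i)]
\item If $k\geq 1$ is a fixed integer and $V(x)=0$ for $x\geq\frac1k-2\delta$, then
\[
\int_{T/2}^{3T}|(F[V]QP)(\tfrac12+it)|^{2k}dt\ll_k T.
\]
\item We have $\int_{T/2}^{3T}|(FQP)(\frac12+it)|^2dt\ll T$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the polynomial $(F[V]QP)^k$ has length at most $T$. The claim follows from Lemma \ref{lem:random} and the mean value theorem \cite[Theorem 9.1]{IK}.

For (ii), we first show that if $V(x)=0$ for $x\geq1+\delta$, then
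\begin{equation}\label{eq:long}
\int_{T/2}^{3T}|(F[V]QP)(\tfrac12+it)|^2dt\ll T.
\end{equation}
Let $W_0\geq\mathbf 1_{[1/2,3]}$ be smooth with compact support, and put $J(x)=\int W_0(u)e^{-ixu}du$. Write $QP=\sum_{a\leq y^2}r(a)a^{-s}$. The integral in \eqref{eq:long} is at most
\[
T\sum_{a,b\leq y^2}r(a)\overline{r(b)}\sum_{m,n}\frac{\lambda(m)\overline{\lambda(n)}}{\sqrt{ambn}}V\Big(\frac{\log m}{\LL}\Big)V\Big(\frac{\log n}{\LL}\Big)J\Big(T\log\frac{am}{bn}\Big).
\]
The terms with $am=bn$ contribute $TJ(0)\,\mathbb E|(F[V]QP)(\X)|^2\ll T$. In the other terms, put $h=am-bn$, and restrict $bn$ to $[Y,2Y]$ by a smooth partition of unity. Since $am,bn\leq T^{1+3\delta}$ and $J$ decays rapidly, we may discard the terms with $|h|>T^{4\delta}$ or $Y<T^{1-\delta}$. For the remaining $h$ and $Y$, the $j$-th derivative of $x\mapsto J(T\log(1+h/x))$ is $O_j(Y^{-j})$ on $[Y,2Y]$. By Lemma \ref{lem:F}(c), the sum over $m$ and $n$ for given $a,b,h,Y$ is $O_F(Y^{-1/11})$. The total is $O_F(T^{10/11+O(\delta)})$, which proves \eqref{eq:long}.

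Let $U$ be smooth, equal to $1$ on $(-\infty,1]$, and equal to $0$ on $[1+\delta,\infty)$. Put $\widetilde U(z)=-\int U'(x)e^{zx}dx$. The integral $\frac{1}{2\pi i}\int\widetilde U(z)e^{-zx}\frac{dz}{z}$ equals $U(x)$ on a vertical line to the right of $0$, and $U(x)-1$ on a line to the left. Let $s=\frac12+it$ with $T/2\leq t\leq3T$. Then
\[
F[U](s)=\frac{1}{2\pi i}\int_{(1)}F(s+z)\widetilde U(z\LL)\frac{dz}{z}.
\]
Move the contour to $\re z=-\frac34$, where $\widetilde U(z\LL)\ll_jT^{-3/4}|z\LL|^{-j}$ for all $j\geq0$. The residue at $0$ is $F(s)$, and a pole of $F$ contributes negligibly. On the new line, the range $|z|>T^{1/10}$ is negligible. In the remaining range, Lemma \ref{lem:F}(a) and \eqref{eq:chi} give
\[
X(s+z)=X(s)\mathfrak c^{-z}\big(1+O_F(|z|^2/T)\big),\qquad\mathfrak c=N(t/2\pi)^2.
\]
Expanding $\bar F(1-s-z)$ as a Dirichlet series, we obtain
\[
F(s)=F[U](s)+X(s)\overline{F[U_\theta](s)}+O_F(T^{-1/4}),
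\]
where $U_\theta(x)=1-U(\theta-x)$ and $\theta=(\log\mathfrak c)/\LL\in[2-\delta,2+\delta]$. To remove the dependence of $\theta$ on $t$, we use Sobolev's inequality
\[
|F[U_\theta](s)|^2\ll\int_{2-\delta}^{2+\delta}\big(|F[U_{\theta'}](s)|^2+|F[\partial_{\theta'}U_{\theta'}](s)|^2\big)d\theta'.
\]
All of these weights vanish for $x\geq1+\delta$, and $|X(s)|=1$. Part (ii) now follows from \eqref{eq:long}.
\end{proof}

\subsection{Estimates to the right of the critical line}

We leave the critical line by convexity, as is customary in proofs of Selberg-type density estimates (compare \cite[\S3]{BLTZ}). Put $\sigma_1=1/\delta$.

\begin{lemma}\label{lem:convex}
Let $s_0\in\{\frac34,1\}$ and $v\in\R$. Suppose that $(s-s_0)\Phi(s)$ is holomorphic in the strip $\frac12\leq\sigma\leq\sigma_1$ and bounded there by a fixed power of $T+|t|$. If
\[
\int_{T/2}^{3T}|\Phi(\tfrac12+it)|^2dt\ll T,\qquad\sup_{t\in\R}|\Phi(\sigma_1+it)|\ll T^{-v(\sigma_1-\frac12)},
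\]
then $\int_{T-1}^{2T+1}|\Phi(\sigma+it)|^2dt\ll T^{1-2v(\sigma-\frac12)}$ for $\frac12\leq\sigma\leq2$.
\end{lemma}

\begin{proof}
Consider
\[
I(\sigma)=\int_{T-1}^{2T+1}\int_\R\Big|\frac{s-s_0}{s}\Phi(s)e^{(s-iu)^2}\Big|^2dt\,du.
\]
The inner integral is a log-convex function of $\sigma$ (see \cite[\S7.8]{Tit}), and so is $I(\sigma)$ by H\"older's inequality. The hypotheses give $I(\frac12)\ll T$ and $I(\sigma_1)\ll T^{1-2v(\sigma_1-\frac12)}$. The integral to be estimated is $O(I(\sigma))$.
\end{proof}

We need a zero density estimate with no loss of logarithms in which the coefficient of $\sigma-\frac12$ exceeds $1$. For $\zeta(s)$, an estimate of this kind was announced by Conrey \cite{Conrey} and proved by Baluyot \cite{Baluyot}. We derive the version that we need.

\begin{lemma}\label{lem:density}
Let $\frac12\leq\sigma\leq\frac32$. The set of $t$ such that $|\sigma+it-\rho|\leq1/\LL$ for some $\rho$ with $T<\gamma\leq2T$ has measure $O(T^{1-1.02(\sigma-\frac12)})$.
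\end{lemma}

\begin{proof}
We use the following theorem, due to Bettin, Chandee, and Radziwi{\l}{\l} \cite[Theorem 1]{BCR} for $q=1$ and to Wu \cite[Theorem 1]{Wu} in general. Fix $\theta<\frac{17}{33}$ and a smooth function $W$ supported in $[1,2]$. If $M(s)=\sum_{n\leq T^\theta}b(n)\psi(n)n^{-s}$ with $|b(n)|\leq1$, then
\[
\int_\R|L(\tfrac12+it,\psi)M(\tfrac12+it)|^2W\Big(\frac tT\Big)dt=\int_\R\lim_{z\to0}\Big(Z(z)+\Big(\frac{qt}{2\pi}\Big)^{-2z}Z(-z)\Big)W\Big(\frac tT\Big)dt+o(T).
\]
Here $\psi_0$ is the principal character modulo $q$, and
\[
Z(z)=L(1+2z,\psi_0)\sum_{(hk,q)=1}\frac{b(h)\overline{b(k)}(h,k)^{1+2z}}{(hk)^{1+z}}.
\]

Take $M=(1/L(\,\cdot\,,\psi))[V]$, where $0\leq V\leq1$, $V=1$ on $[0,0.512]$, and $V=0$ on $[0.515,\infty)$. Let $|z|=1/(3\LL)$. By \eqref{eq:fourier}, $Z(z)$ is the integral against $\widehat V(\xi_1)\widehat V(\xi_2)$ of
\begin{multline*}
L(1+2z,\psi_0)\prod_{p\nmid q}\Big(1-\frac{1}{p^{1+z+z_1}}-\frac{1}{p^{1+z+z_2}}+\frac{1}{p^{1+z_1+z_2}}\Big)\\
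\ll\Big|\frac{L(1+2z,\psi_0)L(1+z_1+z_2,\psi_0)}{L(1+z+z_1,\psi_0)L(1+z+z_2,\psi_0)}\Big|\ll\Xi^3.
\end{multline*}
For the last step, note that replacing $L(\,\cdot\,,\psi_0)$ by $\zeta$ changes the quotient by a factor $1+O_q(\Xi/\LL)$, and that $1/\zeta(s)\ll|s-1|$ for $\sigma\geq1$. Thus $Z(z)\ll1$ on this circle, and the limit above is $O(1)$ by the maximum principle. Covering $[T/2,3T]$ by finitely many weights, we see that $\Phi(s)=L(s,\psi)M(s)-1$ satisfies the mean square hypothesis of Lemma \ref{lem:convex}.

The coefficients of $\Phi$ are bounded by the divisor function and vanish for $n\leq T^{0.512}$. Hence $\Phi(\sigma_1+it)\ll T^{-0.512(\sigma_1-2)}$, and Lemma \ref{lem:convex} applies with $v=0.51$.

We may assume that $\sigma\geq\frac12+2/\LL$. If $|\sigma+it-\rho|\leq1/\LL$, then by subharmonicity
\[
1=|\Phi(\rho)|^2\ll\LL^2\int_{\sigma-2/\LL}^{\sigma+2/\LL}\int_{t-2/\LL}^{t+2/\LL}|\Phi(\sigma'+it')|^2dt'd\sigma'.
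\]
The lemma follows upon integrating over all such $t$.
\end{proof}

\subsection{Completion of the proofs}

Define $\eta$ by $\NN(T;\psi,F)=\eta T\LL$. By \eqref{eq:count}, we have $0\leq\eta\leq1$.

\begin{proposition}\label{prop:upper}
We have $\sum_{T<\gamma\leq2T}|H(\rho)|\ll\eta^{1/2000}T\LL$.
\end{proposition}

\begin{proof}
Let $n(s)$ be the number of zeros $\rho$, with multiplicity, such that $T<\gamma\leq2T$, $F(\rho)\neq0$, and $|s-\rho|\leq1/\LL$. The functional equations imply that $n(1-\bar s)=n(s)$. Put
\[
R_1(s)=Q(s)\bar P(1-s),\qquad R_2(s)=P(s)\bar Q(1-s),\qquad x=(\sigma-\tfrac12)\LL.
\]
The zeros with $F(\rho)=0$ do not contribute to the sum. We bound each remaining $|H(\rho)|$ by the mean of $|H|$ over the disc of radius $1/\LL$ about $\rho$, and we reflect the region $\sigma<\frac12$ across the critical line. Since $q,N\leq T^\delta$, it follows from \eqref{eq:chi}, \eqref{eq:H}, and \eqref{eq:Hdual} that
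\begin{equation}\label{eq:area}
\sum_{T<\gamma\leq2T}|H(\rho)|\ll\LL^2\sum_{j=1}^2\int_{1/2}^{3/2}e^{(1+\delta)x}\int_{T-1}^{2T+1}|F(s)R_j(s)|\,n(s)\,dt\,d\sigma.
\end{equation}
Fix $\sigma\in[\frac12,\frac32]$, and let $\|\cdot\|_r$ denote the $L^r$ norm for the measure $dt/T$ on $[T-1,2T+1]$.

We split $F$ into $100$ pieces. For $1\leq k\leq99$, let $u_k=\frac{1}{k+1}-3\delta$, and fix a smooth function $0\leq V_k\leq1$ which equals $1$ on $(-\infty,u_k]$ and $0$ on $[u_k+\delta,\infty)$. Put $u_{100}=0$ and
\[
D_1=F-F[V_1],\qquad D_k=F[V_{k-1}-V_k]\quad(2\leq k\leq99),\qquad D_{100}=F[V_{99}].
\]
Then $F=D_1+\cdots+D_{100}$. On the critical line, we have $|R_j|=|QP|$. Since $u_{k-1}+\delta=\frac1k-2\delta$ for $k\geq2$, Lemma \ref{lem:line} gives
\[
\int_{T/2}^{3T}|(D_kR_j)(\tfrac12+it)|^{2k}dt\ll T,\qquad1\leq k\leq100.
\]
The Dirichlet series for $D_k$ is supported on integers of size at least $T^{u_k}$, and $u_k\leq\frac12$. On the line $\re s=\sigma_1$, we therefore have
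\[
D_kR_j\ll T^{-u_k(\sigma_1-2)}y^{\sigma_1+1}\leq T^{-(u_k-2\delta)(\sigma_1-\frac12)}.
\]
Applying Lemma \ref{lem:convex} to $(D_kR_j)^k$, we conclude that
\begin{equation}\label{eq:pieces}
\|D_kR_j\|_{2k}\ll e^{-(u_k-2\delta)x}.
\end{equation}

Next, we estimate $n(s)$. Fujii's moment bounds for increments of the argument of $L(s,\psi)$ (\cite{Fujii1}; see also \cite[\S9.25]{Tit}) show that for each fixed $r\geq1$,
\[
\int_{T-1}^{2T+1}\Big(\sum_{|\gamma-t|\leq1/\LL}1\Big)^rdt\ll_rT.
\]
In particular, $\|n\|_{1000}\ll1$. By the definition of $\eta$ and Lemma \ref{lem:density}, the set of $t$ with $n(\sigma+it)\neq0$ has measure
\[
\ll T\min(\eta,e^{-1.02x})\leq T\eta^\epsilon e^{-1.02(1-\epsilon)x},\qquad\epsilon=\tfrac{1}{500}.
\]
Let $r=2k/(2k-1)\in(1,2]$. H\"older's inequality gives
\begin{equation}\label{eq:n}
\|n\|_r\ll\big(\eta^\epsilon e^{-1.02(1-\epsilon)x}\big)^{(1-\epsilon)/r}\|n\|_{r/\epsilon}\ll\eta^{1/2000}e^{-1.01(1-\frac{1}{2k})x}.
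\end{equation}

For $k\leq99$, we have $u_k\geq\frac{1}{2k}-3\delta$, and hence
\[
u_k+1.01\Big(1-\frac{1}{2k}\Big)\geq1.005-3\delta.
\]
For $k=100$, the left side equals $1.00495$. If $\delta\leq10^{-4}$, then \eqref{eq:pieces}, \eqref{eq:n}, and H\"older's inequality yield
\[
e^{(1+\delta)x}\int_{T-1}^{2T+1}|F(s)R_j(s)|\,n(s)\,dt\ll T\eta^{1/2000}e^{-0.004x}.
\]
We insert this into \eqref{eq:area} and use $d\sigma=dx/\LL$ to finish the proof.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:main} and \ref{thm:double}]
The leading constant in Proposition \ref{prop:first} is positive and does not depend on $F$ or $\psi$. Combining that proposition with Proposition \ref{prop:upper}, we obtain $T\LL\ll\eta^{1/2000}T\LL$ with an absolute implied constant, once $T$ is large in terms of $F$ and $\psi$. Thus $\eta$ is bounded below by a positive absolute constant. The two choices of $F$ give the two theorems.
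\end{proof}

\end{document}
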